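\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\A}{\mathcal A}
\newcommand{\J}{\mathcal J}
\newcommand{\R}{\mathcal R}
\newcommand{\bx}{\mathbf x}
\newcommand{\bv}{\mathbf v}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{King models, the Antonov operator, absence of embedded eigenvalues, and Landau damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study the linearized gravitational Vlasov-Poisson system in three dimensions, for spherically symmetric perturbations of an isolated galaxy. The steady state is any King model, an isotropic polytrope with exponent $1$, $2$ or $3$, or any other compactly supported state given by a function of the energy that has negative derivative and is analytic up to the cutoff. We prove that the Antonov operator has no eigenvalues, and no singular spectrum, in its essential spectrum, except possibly at an explicit discrete set of thresholds. There is no external potential, no small parameter, and no monotonicity hypothesis on the period function. Hence an undamped oscillation of the gravitational force can only occur in a spectral gap or at a threshold. The proof shows that a mode in resonance with the stars must be analytic at the centre of the galaxy, and that this is incompatible with the logarithmic singularities that the outermost orbits carry from the edge to the centre.
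\end{abstract}

\section{Introduction}

The phase-space density $f(t,\bx,\bv)$ of an isolated galaxy and its potential $U$ satisfy
\begin{equation}\label{VP}
\partial_tf+\bv\cdot\nabla_{\bx}f-\nabla U\cdot\nabla_{\bv}f=0,\qquad \Delta U=4\pi\int f\,d\bv,\qquad \bx,\bv\in\mathbb R^3.
\end{equation}
The standard steady states are $f_0=\Phi(E_0-E)$, where $E=\frac12|\bv|^2+U_0(\bx)$. For the King models $\Phi(\e)=(e^\e-1)_+$, and for the polytropes $\Phi(\e)=\e_+^k$ \cite{BT}. An old question, going back to Lynden-Bell \cite{LB}, is whether small perturbations of these states are damped or oscillate forever.

For spherically symmetric perturbations the linearized dynamics is the wave equation $\partial_t^2h+\A h=0$, where $\A$ is the Antonov operator. Its essential spectrum consists of the numbers $(2\pi l/T)^2$, with $l\geq1$ an integer and $T$ the radial period of a star of the galaxy. The physical picture behind Landau damping is that an oscillation at such a frequency gives its energy to the resonant stars and dies out. In mathematical terms, $\A$ should have no embedded eigenvalues. For compactly supported galaxies this has been proved when the stars are a small perturbation of a fixed central mass. King models and polytropes contain no such small parameter.

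We prove it for all King models, for the polytropes with $k=1,2,3$, and for the other steady states of Subsection~\ref{steady}, at every frequency that is not a threshold. Our main result, Theorem~\ref{main}, is that
\[
\sigma_{\rm sing}(\A)\cap\sigma_{\rm ess}(\A)\subset\Theta:=\{(2\pi l/T)^2:\ l\geq1,\ T\in\mathcal T\}.
\]
Here $\sigma_{\rm sing}$ is the closure of the set of eigenvalues together with the singular continuous spectrum. The finite set $\mathcal T$ consists of the period at the centre, and of the end values and critical values of the period on the orbits of energy $E_0$. The consequence for Landau damping is Theorem~\ref{damping}.

The argument does not estimate the size of the self-gravitation. The potential $\psi$ of an embedded mode has a vanishing Fourier coefficient on a whole curve of resonant orbits. We deduce that $\psi$ is analytic, first between the centre and the edge of the galaxy and then at the centre. On the other hand, the density of the steady state vanishes at the edge like a half-integer power of the distance. For this reason the period of a star that almost reaches the edge contains a logarithm. These stars move on almost radial orbits, so they bring all the powers of this logarithm to the centre, where each power has to cancel. We solve the resulting infinite system of conditions and find that $\psi=0$.

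Section~\ref{prel} introduces the steady states, their orbits and the Antonov operator. Section~\ref{spec} reduces the problem to an integral equation and proves that its solutions are analytic. Their expansions at the edge and at the centre are obtained in Section~\ref{expa}. The main theorem is proved in Section~\ref{abs} and applied to the dynamics in Section~\ref{land}. Section~\ref{concl} lists what remains open. The Appendix contains auxiliary results on Abel equations and on integrals along orbits.

\subsection{Previous results}

The positivity of $\A$ goes back to Antonov \cite{An}. Had\v zi\'c, Rein and Straub \cite{HRS} and Kunze \cite{Ku} determined the essential spectrum. Following Mathur \cite{Ma}, they gave Birman-Schwinger criteria for eigenvalues below it. Moreno, Rioseco and Van Den Bosch \cite{MRV} identified the absolutely continuous spectrum. The simulations of Straub \cite{St} show damping for some King models and polytropes and undamped oscillations for others, so eigenvalues in the gaps are expected to occur.

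Our starting point is the scattering theory of Weder \cite{We} for plane-symmetric polytropes and King states. He proves Landau damping on the absolutely continuous subspace. He also shows that the embedded singular spectrum lies in the union of the thresholds and of an exceptional set of measure zero, on which a boundary value of the Birman-Schwinger operator has the eigenvalue one. Theorem~\ref{main} says that in three dimensions the corresponding exceptional set is empty.

The closest result on embedded eigenvalues is due to Had\v zi\'c, Rein, Schrecker and Straub \cite{HRSS}. They exclude them for shells of small mass around a point mass, with a fixed modulus of angular momentum. Had\v zi\'c and Schrecker \cite{HS} obtained decay rates for small polytropic shells around a point mass, without the last restriction. For BGK waves in plasmas see \cite{HM} and \cite{We2}.

Several of our tools are borrowed. The description of orbits by chords is due to H\'enon \cite{He}. The integration by parts in \eqref{parts} is used in \cite{HRSS}. Proposition~\ref{trace} is the usual vanishing of traces in stationary scattering theory \cite{Ag}, \cite{We}. Analyticity by deformation of contours goes back to Hopf \cite{Ho} and, in spectral theory, to Aguilar and Combes \cite{AC}. The use of branching as an obstruction is in the spirit of Ziglin \cite{Zi}.

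\section{Preliminaries}\label{prel}

\subsection{Notations and definitions}

We write
\[
r=|\bx|,\quad s=r^2,\quad p=\bx\cdot\bv,\quad w=p/r,\quad \e=E_0-E,\quad \lambda=\tfrac12|\bx\times\bv|^2 .
\]
A function keeps its name when we change variables. Square brackets, as in $F[s_1,s_2,s_3]$, denote divided differences. The positive constants $C$ and $c$ may change from line to line.

Let $q\geq4$ be the integer fixed in Subsection~\ref{steady}. Consider a monomial $X^\alpha\log^jX$, with $\alpha\in\frac12\mathbb N_0$ and $j\in\mathbb N_0$. Its \emph{degree} is $\alpha$ and its \emph{order} is $\alpha-qj$. Its \emph{level} is $j$ if $\alpha$ is an integer and $j+1$ otherwise. It is \emph{admissible} if it is a product of powers of
\[
X,\qquad X^{q-1/2},\qquad X^q\log X .
\]
Equivalently, $\text{degree}\geq q\cdot\text{level}-\frac12$. Admissible monomials have order $\geq0$. There are finitely many of each degree, but infinitely many of each order.

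Throughout, $M\in\frac14+\mathbb N_0$. We write $f\in\R_M(X)$ if, as $X\downarrow0$, $f$ is a linear combination of admissible monomials plus $O(X^M)$. For a function on a small square $0<x,\lambda<c$, we write $f\in\R_M(x,\lambda)$ if, up to $O(\lambda^M)$, it is a combination of admissible monomials in $\lambda$ with coefficients in $\R_M(x)$. These classes are stable under products and under composition with analytic functions. We drop the index $M$ if the property holds for all $M$, and then we also regard $f$ as a formal series. The order of a product of monomials is the sum of their orders.

\subsection{Steady states}\label{steady}

We assume that $f_0=\Phi(\e)$ is a nontrivial, spherically symmetric, compactly supported steady state of \eqref{VP}, and that
\begin{equation}\label{hyp}
\Phi=0\text{ on }(-\infty,0],\qquad \Phi'>0\text{ on }(0,\infty),\qquad \Phi|_{[0,\infty)}\text{ is real analytic, also at }0 .
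\end{equation}
This includes all King models and the polytropes with $k=1,2,3$; for their existence see \cite{BT}, \cite{RR}. Let $k\geq1$ be the order of the zero of $\Phi|_{[0,\infty)}$ at $0$, and put
\[
q:=k+3 .
\]
Scaling preserves \eqref{hyp}, so we take the radius of the galaxy equal to one. With $Y=E_0-U_0$, the density is
\[
\varrho(Y)=4\pi\sqrt2\int_0^Y\Phi(\e)\sqrt{Y-\e}\,d\e=Y^{q-3/2}(\varrho_0+O(Y)).
\]
The last factor is analytic, $\varrho_0>0$, and $\varrho'(Y)=\int\Phi'\,d\bv$. We define
\[
F(s):=sY,\qquad g:=-F'(1)>0 .
\]

\begin{proposition}\label{propF}
\begin{enumerate}
\item[\rm(a)] $F$ extends analytically to a neighbourhood of $[0,1)$. Near $s=1$ it is an analytic function of $\sqrt{1-s}$, whose lowest non-integer power is
\[
-g_1(1-s)^{q+1/2},\qquad g_1=\pi\varrho_0\,g^{q-3/2}/(q^2-\tfrac14).
\]
In particular $F\in C^4([0,1])$.
\item[\rm(b)] $F''<0<F'''$ on $[0,1]$.
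\end{enumerate}
\end{proposition}

\begin{proof}
The Poisson equation is $4sY_{ss}+6Y_s=-4\pi\varrho(Y)$. Its regular solution is analytic on $[0,1)$; at $s=0$ this follows by iterating the integral equation in a disc. Near the edge, take $\sqrt Y$ as the independent variable. Then $r$ and $m=r^2U_0'$ solve the analytic system
\[
\frac{dr}{d\sqrt Y}=-\frac{2\sqrt Y\,r^2}{m},\qquad \frac{dm}{d\sqrt Y}=-\frac{8\pi\sqrt Y\,r^4\varrho(Y)}{m}.
\]
Hence $\sqrt Y$ is analytic in $\sqrt{1-s}$. Comparing the lowest non-integer powers in the Poisson equation gives $g_1$.

For (b), note that $-4F''=4\pi\varrho+U_0'/r$ and $U_0'/r=4\pi\int_0^1\varrho(Y(\sigma^2s))\sigma^2d\sigma$. Both claims follow because $Y_s<0$ on $[0,1]$.
\end{proof}

\subsection{The orbits and the thresholds}

The radial motion of a star obeys
\[
\dot s=2p,\qquad \dot p=2(F'(s)-\e),\qquad \tfrac12p^2=F(s)-\e s-\lambda .
\]
Every pair $0\leq s_-\leq s_+\leq1$ is the pair of turning points of one orbit, determined by $F(s_\pm)=\e s_\pm+\lambda$. We use all these orbits, although only those with $\e>0$ are populated. The half period is
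\begin{equation}\label{period}
\tau=\frac T2=\int_0^\pi\bigl(-8F[s_-,s(\vartheta),s_+]\bigr)^{-1/2}d\vartheta,\qquad s(\vartheta)=s_-+(s_+-s_-)\sin^2\frac\vartheta2 .
\end{equation}
For $s_+<1$ it is a symmetric analytic function of $s_\pm$. It is therefore analytic in $(\e,\lambda)$, also at the circular orbits.

Define the increasing coordinate $z\in[-1,1]$ by $F(s)=(1-z^2)\max F$. Let $a$ and $b$ be its values at $s_-$ and $s_+$. The radial orbits have $a=-1$. Since $\e=F[s_-,s_+]$, the populated orbits form the triangle
\[
\triangle:=\{(a,b):\ -1<a<b<-a\}.
\]
The time elapsed since the pericentre is
\begin{equation}\label{time}
t(z)=\int_a^z\frac{Q(a,z',b)\,dz'}{\sqrt{(z'-a)(b-z')}},\qquad Q>0 .
\end{equation}
Moreover, $d\e\,d\lambda=(s_+-s_-)F[s_-,s_-,s_+]F[s_-,s_+,s_+]\,ds_-ds_+$. On $\triangle$ we write $\Phi'(\e)\,d\e\,d\lambda=\varpi\,da\,db$. The functions $Q$, $T$ and $\varpi/(b-a)$ are $C^2$ up to the boundary. They extend holomorphically, with the same bounds, in those of their variables that stay away from $1$. By \eqref{period} and $F'''>0$,
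\begin{equation}\label{mono}
\partial_aT\geq c,\qquad \partial_bT\geq c\qquad\text{for }-1\leq a\leq b\leq1 .
\end{equation}

Let $\theta(b):=T(-b,b)$, $0\leq b\leq1$, be the period at the cutoff energy. Put $T_c:=T(-1,-1)$, $T_0:=\theta(1)$, and
\[
\mathcal T:=\{T_c,\ \theta(0),\ T_0\}\cup\{\theta(b):\ 0<b<1,\ \theta'(b)=0\}.
\]
The function $\theta$ is analytic on $[0,1)$. By Proposition~\ref{edge}(a) with $\e=0$, it has no critical points in some interval $(1-c,1)$. So $\mathcal T$ is finite, and the set of thresholds $\Theta$ defined in the Introduction is discrete. The range of $T$ on $\overline\triangle$ is $[T_c,T_{\max}]$, where $T_{\max}=\max\theta\in\mathcal T$.

\subsection{The linearized system and the Antonov operator}

Let $\mathcal H$ be the space of spherically symmetric functions in $L^2(\{\e>0\},\Phi'(\e)\,d\bx\,d\bv)$ that are odd in $\bv$. Let $\mathcal L=L^2((0,1),4\pi r^2dr)$, and define the bounded operator $\J:\mathcal H\to\mathcal L$ by
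\[
\J h=\sqrt{4\pi}\int\Phi'\,wh\,d\bv,\qquad \J^*\chi=\sqrt{4\pi}\,w\chi .
\]
Let $\A_0$ be minus the square of $\bv\cdot\nabla_{\bx}-\nabla U_0\cdot\nabla_{\bv}$. It is the direct integral over $\triangle$ of the operators $-d^2/dt^2$ on $(0,\tau)$ with Dirichlet conditions. By \eqref{mono} it is absolutely continuous. The Antonov operator is
\[
\A:=\A_0-\J^*\J,\qquad D[\A]=D[\A_0].
\]
We recall three facts \cite{HRS}, \cite{Ku}, \cite{MRV}. First, if $\Phi'h$ is the odd part of a spherically symmetric solution of the linearization of \eqref{VP}, and $\mathbf F$ is the radial force that this solution induces, then
\begin{equation}\label{wave}
\partial_t^2h+\A h=0,\qquad \partial_t\mathbf F=\sqrt{4\pi}\,\J h .
\end{equation}
Second, Antonov's bound gives $\A\geq\inf_{r<1}U_0'/r>0$. Third,
\[
\sigma_{\rm ess}(\A)=\sigma(\A_0)=\bigcup_{l\geq1}\bigl[(2\pi l/T_{\max})^2,(2\pi l/T_c)^2\bigr].
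\]

\section{Spectral analysis of the Antonov operator}\label{spec}

\subsection{The operator $K(\om)$}

For $\im\om>0$ let $K(\om):=\J(\A_0-\om^2)^{-1}\J^*$. Given $\chi\in\mathcal L$, define $u$ by $u\,dz=\chi\,dr$. We let $K$ act on $\chi$ or on $u$, as convenient. Let $z_<$ and $z_>$ be the smaller and the larger of $z,z'$. The Dirichlet Green function and $d\bv=2\pi r^{-2}dw\,d\lambda$ give
\begin{equation}\label{kernel}
\begin{gathered}
K\chi=\frac{16\pi^2}{r^2}\int_{-1}^1\mathcal K(z,z')u(z')\,dz',\qquad
\mathcal K=\iint_{a<z_<,\ z_><b<-a}\frac{\varpi P}{\om\sin\om\tau}\,db\,da,\\
P=\sin(\om t(z_<))\,\sin(\om(\tau-t(z_>))).
\end{gathered}
\end{equation}
Put $T_l:=2\pi l/\om$ for $l\geq1$. For real $\om$, an orbit is \emph{resonant} if $T=T_l$ for some $l\geq1$.

\begin{proposition}\label{lap}
$K(\om)$ is Hilbert-Schmidt. It extends continuously in this norm to the points $\om>0$ with $\om^2\notin\Theta$, and $|\mathcal K|\leq C\min(r,r')^2$ locally uniformly in $\om$.
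\end{proposition}

\begin{proof}
By \eqref{time}, $|t|\leq C$ and $|\partial_bt(z)|\leq C|b-a|^{-1/2}|b-z|^{-1/2}$. Since $\varpi=O(|b-a|)$,
\begin{equation}\label{bounds}
|\varpi P|\leq C,\qquad |\partial_b(\varpi P)|\leq C|b-z_>|^{-1/2}.
\end{equation}
Up to a function of $T$ that is holomorphic near $[T_c,T_{\max}]$, $1/\sin\om\tau$ is a finite linear combination of the $(T-T_l)^{-1}$. As $P=0$ at $b=z_>$,
\begin{equation}\label{parts}
\int_{z_>}^{-a}\frac{\varpi P\,db}{T-T_l}=\frac{\varpi P}{\partial_bT}\log(T-T_l)\Big|_{b=-a}-\int_{z_>}^{-a}\partial_b\Bigl(\frac{\varpi P}{\partial_bT}\Bigr)\log(T-T_l)\,db .
\end{equation}
By \eqref{mono}, the logarithm is bounded in $L^3(db)$ and depends continuously on $\om$ in that norm, up to the real axis. So the last integral is bounded and continuous in $\om$. Since $T_l\notin\mathcal T$, the boundary term is bounded near $a=-1$, and it is bounded and continuous in $\om$ as an element of $L^2(da)$. The range of $a$ has length at most $C\min(r,r')^2$. This proves the bound and the pointwise continuity of $\mathcal K$. The Hilbert-Schmidt norm is a multiple of the norm of $\mathcal K/(rr')$ in $L^2(dr\,dr')$, so dominated convergence finishes the proof.
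\end{proof}

From now on, until the end of the proof of Theorem~\ref{rigid}, we fix $\om>0$ with $\om^2\in\sigma_{\rm ess}(\A)\setminus\Theta$. A \emph{mode} is a solution $\chi\in\mathcal L$ of $\chi=K(\om)\chi$. Its potential is $\psi(r)=-\int_r^1\chi$, so that $u=d\psi/dz$. We only consider the indices $l$ with $T_c<T_l<T_{\max}$. There is at least one.

Let $e=(e_l(a))$ be piecewise constant functions with values $\pm1$, and let $\mu>0$. We denote by $K^{e,\mu}$ the operator obtained from $K(\om)$ by replacing each $(T-T_l)^{-1}$ with $(T-T_l+i\mu e_l(a))^{-1}$. By the proof above, its kernel obeys the same bound, uniformly in $\mu$.

\begin{proposition}\label{trace}
Let $\chi$ be a mode.
\begin{enumerate}
\item[\rm(a)] $\chi$ is bounded and tends to zero at $r=1$.
\item[\rm(b)] On every resonant orbit in $\triangle$,
\begin{equation}\label{res}
\int_a^bu\sin\om t\,dz=0,\qquad\text{or equivalently}\qquad \int_0^\tau\psi\cos\om t\,dt=0 .
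\end{equation}
\item[\rm(c)] For any $e$, $K^{e,\mu}u\to u$ as $\mu\downarrow0$, pointwise and locally boundedly on $(-1,1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The bound on $\mathcal K$ gives first $|\chi|\leq Cr^{-1/2}$ and then $|\chi|\leq C$. As $r\to1$, the domain of integration in \eqref{kernel} shrinks to the nonresonant point $(-1,1)$. This proves (a). For $\im\om'>0$,
\[
(K(\om')\chi,\chi)=C\sum_{n\geq1}\iint_\triangle\frac{\bigl|\int_a^bu\sin(\pi nt/\tau)\,dz\bigr|^2}{(\pi n/\tau)^2-\om'^2}\,\frac{\varpi}{\tau}\,da\,db .
\]
As $\om'\to\om$, the imaginary part of the left-hand side tends to zero, and each term on the right has nonnegative imaginary part. The numerators are continuous, so by \eqref{mono} they vanish on the resonant curves. This is (b).

For fixed $a$, the limits of the $b$-integral for the two signs differ by a residue. On a resonant orbit $P=\pm\sin\om t(z)\sin\om t(z')$. By (b), the residue vanishes after integration against $u(z')$. This proves (c).
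\end{proof}

\subsection{Analyticity of the modes}

The freedom in the choice of signs allows us to move contours to both sides of the real axis.

\begin{theorem}\label{analytic}
The potential of a mode is real analytic for $-1<z<1$.
\end{theorem}

\begin{proof}
Fix $z_0\in[0,1)$ and a small $\ell>0$. Let $D$ be the union of the squares $|\re z\mp z_0|+|\im z|<\ell$, and let $I=D\cap\mathbb R$. The real axis cuts $D$ into two or four triangles $D_j$. Let $\mathcal X$ be the Banach space of holomorphic functions on $D$, normed by the supremum of their $L^2$ norms on the segments contained in $D$. For $v\in L^2(I)$, let $\tilde v$ be equal to $v$ on $I$ and to $u$ outside $I$.

\emph{Claim.} For each $j$ there are signs $e$ such that, for $v\in\mathcal X$, the function $K^{e,\mu}\tilde v$ extends from the base of $D_j$ to a bounded holomorphic function $f_j$ on $D_j$. The part of $f_j$ that is linear in $v$ is bounded by $C\ell^{1/2}\|v\|_{\mathcal X}$, and the rest by $C$, uniformly for small $\ell$ and $\mu$.

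Assume the claim. Let $f$ be equal to $f_j$ on $\partial D\cap\partial D_j$, and put
\[
S_\mu v(z):=\frac1{2\pi i}\oint_{\partial D}\frac{f(z')\,dz'}{z'-z}.
\]
The Cauchy integral is bounded from $L^2$ of a segment to $L^2$ of any other segment, with an absolute constant. So $S_\mu$ is an affine map of $\mathcal X$ with Lipschitz constant $C\ell<\frac12$. By Cauchy's theorem, on $I$ we have
\[
S_\mu v=P_-f^{\rm up}+P_+f^{\rm down}.
\]
Here $f^{\rm up}$ and $f^{\rm down}$ are the functions $K^{e,\mu}\tilde v$ of the upper and lower triangles, and $P_\pm$ are the Riesz projections restricted to $I$, so that $P_++P_-=1$. This formula extends $S_\mu$ to a contraction of $L^2(I)$. By Proposition~\ref{trace}(c), $S_\mu u\to u$ in $L^2(I)$. Hence the fixed points of $S_\mu$, which are bounded in $\mathcal X$, converge to $u$ in $L^2(I)$. By Montel's theorem, $u$ extends holomorphically to $D$.

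\emph{Proof of the claim for $z_0>0$.} Given $z\in D_j$, deform $[-1,1]$ into a path $\gamma$ as follows. Replace the base of $D_j$ by the two segments that join its end points to $z$. Replace the opposite interval by the negatives of these segments. In \eqref{kernel} let $a,z',b$ run over $\gamma$, ordered along $\gamma$. This makes sense because $\gamma=-\gamma$. We shall choose the $e_l$ constant near $\pm z_0$, and such that
\begin{equation}\label{sign}
e_l(a)\,\im T\geq0\qquad\text{wherever }\re T=T_l .
\end{equation}
Then the denominators do not vanish. Parametrizing the segments affinely, we see that the integral is holomorphic in $z$ and tends to $K^{e,\mu}\tilde v$ as $z$ becomes real.

Arcs of $\gamma$ are comparable to their chords, so \eqref{bounds} still holds. The slopes of $\gamma$ are at most one. Hence $\re T$ increases with $b$ at a rate bounded below, and $\re\theta(-a)-T_l$ has uniformly simple zeros. By \eqref{sign}, $T-T_l+i\mu e_l$ has a bounded continuous argument. So \eqref{parts} bounds the deformed kernel uniformly, which gives the claim.

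It remains to arrange \eqref{sign}. Only pairs with $a$ or $b$ in $D$ matter. They lie near one of the at most four points of $\{T=T_l\}\cap\overline\triangle$ that have a coordinate equal to $\pm z_0$. By \eqref{mono} these points have different abscissae, so we can choose $e_l$ separately near each. Suppose that only one coordinate is $\pm z_0$, or that both coordinates are equal. Then by \eqref{mono} $\im T$ has the sign of the imaginary part of $\gamma$ in that square.

The remaining point is $(-z_0,z_0)$. There $c_1=\partial_aT$ and $c_2=\partial_bT$ are different, because $T_l\notin\mathcal T$. The points $\alpha=a+z_0$ and $\beta=z_0-b$ lie on the same broken line with end points $\pm\ell$, or on its continuation along the real axis. When $\re T=T_l$ both are $O(\ell)$, and
\[
c_1\re\alpha-c_2\re\beta=O(\ell^2),\qquad \im T=(c_1+O(\ell))\im\alpha-(c_2+O(\ell))\im\beta .
\]
Divide real parts by $\ell$, and imaginary parts by that of the vertex of the broken line. The line becomes the graph of the tent function $n$, with support $[-1,1]$ and maximum $1$. Suppose that $c_1>c_2$; the other case is symmetric. The rescaled points $c_1\alpha$ and $c_2\beta$ lie on the graphs of $c_1n(\cdot/c_1)$ and $c_2n(\cdot/c_2)$, and their abscissae differ by $O(\ell)$. If $\im\beta=0$, the rescaled $\im T$ is nonnegative. Otherwise $c_2\beta$ lies on the smaller tent. The sides of the larger tent are parallel to those of the smaller one, are displaced horizontally by $c_1-c_2$, and have slopes of modulus at least $\frac12$. So the ordinate of $c_1\alpha$ exceeds that of $c_2\beta$ by at least $(c_1-c_2)/3$, and the rescaled $\im T$ is positive. Thus \eqref{sign} can be arranged here too.

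\emph{Proof of the claim for $z_0=0$.} Since $\theta(0)\in\mathcal T$, there is an $a_1<0$ such that no point of $\overline\triangle$ with $a\geq a_1$ is resonant. Take $\ell\ll|a_1|$ and $e_l=\operatorname{sign}\im z$. For the orbits with $a<a_1$ the limit $b=-a$ lies outside $I$. We only deform $I$ into the two segments through $z$, and we argue as above.

For the orbits with $a>a_1$ there are no small denominators. We use the polygon with vertices $-\ell,z,-z,\ell$ if $|\arg(-z)|<3\pi/5$, and the polygon with vertices $-\ell,-z,z,\ell$ if $|\arg z|<3\pi/5$. These paths are symmetric, and their arcs are uniformly comparable to their chords. We obtain holomorphic extensions, with the required bounds, from the two halves of $I$ to two overlapping sectors of $D$. They agree on the overlaps if this part of $K^{e,\mu}\tilde v$ is real analytic at $z=0$, which we now check.

Let $s_1$ correspond to $z=-\ell/2$. The orbits through $s$ with $a>-\ell/2$ stay where $v$ is analytic. On them the solution of the Dirichlet problem is analytic in $(s,p,\e)$, as one sees by writing it with the periodic Green function along the flow. They fill the region
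\[
\e>0,\qquad \e(s-s_1)+\tfrac12p^2<F(s)-F(s_1).
\]
Dilations of $p$ and $\e$ that are analytic in $s$ map this region onto a fixed one, so its contribution is analytic. For each $a\leq-\ell/2$ the solution is $\sqrt{b-z}$ times an analytic function of $(z,b)$ near $(0,0)$, and it is analytic in $z$ for larger $b$. Its integral over $z<b<-a$ is therefore analytic at $z=0$, uniformly in $a$.
\end{proof}

By \eqref{mono}, the set $\{T=T_l\}$ is a connected analytic curve that starts on the diagonal $a=b$ and meets $\triangle$. It ends at a point $(-1,b)$ with $|b|<1$ if $T_l<T_0$, and at a point $(a,1)$ with $|a|<1$ if $T_l>T_0$. We say that $\psi$ is \emph{analytic at the centre} if it extends analytically to $s=0$ as a function of $s$.

\begin{corollary}\label{centre1}
Equation \eqref{res} holds on the whole curve $\{T=T_l\}$, including its unpopulated orbits. If some $T_l<T_0$, then $\psi$ is analytic at the centre.
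\end{corollary}

\begin{proof}
The integral in \eqref{res} is analytic in $(a,b)$ for $-1<a<b<1$. This gives the first statement. If $T_l<T_0$, the curve is the graph of a function $b(a)$ that is analytic near $a=-1$. Split the first integral in \eqref{res} at a point $z_1$ close to $-1$. The part over $(z_1,b(a))$ is analytic at $a=-1$, by Theorem~\ref{analytic}. Hence so is the part over $(a,z_1)$. There $\sin\om t$ is $\sqrt{z-a}$ times a nonvanishing analytic function, and Proposition~\ref{abel}(a) applies.
\end{proof}

\section{The modes at the edge and at the centre}\label{expa}

\subsection{Asymptotic expansions}

On a nonresonant orbit let $h$ solve $-\ddot h-\om^2h=\dot\psi$ with Dirichlet conditions, and put $G:=\psi+\dot h$. Then $\ddot G+\om^2G=\om^2\psi$, and $\dot G=0$ at the turning points. Let $G_-$ and $G_+$ be the values of $G$ at the pericentre and at the apocentre. We have
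\begin{gather}
G=G_-\cos\om t+\om\int_0^t\sin\om(t-t')\,\psi\,dt'=G_+\cos\om(\tau-t)+\om\int_t^\tau\sin\om(t'-t)\,\psi\,dt',\label{Gt}\\
G_+\sin\om\tau=\om\int_0^\tau\psi\cos\om t\,dt,\qquad G_-=G_+\cos\om\tau+\om\int_0^\tau\psi\sin\om t\,dt.\label{Gpm}
\end{gather}
If $\mathbf X(t)$ is the trajectory that starts at $(\bx,\bv)$, then also
\begin{equation}\label{Gper}
G(\bx,\bv)=\frac{\om}{2\sin\om\tau}\int_0^T\cos\om(t-\tau)\,\psi(\mathbf X(t))\,dt .
\end{equation}

Suppose that $\psi$ is analytic at the centre. Then $G$ is analytic in $(s,p,\e)$ near every orbit with $a=-1$ and $b<1$. Indeed, the integral in \eqref{Gper} is analytic, and by \eqref{res} it vanishes at the zeros of $\sin\om\tau$, which are simple. If $\psi$ is not analytic at the centre, then by Corollary~\ref{centre1} no radial orbit is resonant. In both cases $G$ is bounded on the populated orbits that pass near the centre or near the edge. In these two regions we can therefore differentiate the equation $r^2\chi=16\pi^2\iint\Phi'h\,d\e\,d\lambda$ of the mode. We get
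\begin{equation}\label{poisson}
\Delta\psi=4\pi\int\Phi'G\,d\bv-4\pi\varrho'(Y)\psi,\qquad \int\Phi'G\,d\bv=\frac{4\pi}{\sqrt s}\iint\Phi'(\e)\,G\,\frac{d\e\,d\lambda}{|p|}.
\end{equation}

Near the edge we use the coordinate $y:=F(s)$. For orbits with apocentre near the edge we put
\[
x:=F(s_+),\qquad \delta:=\e+\lambda,\qquad\text{so that}\qquad \e=\frac{x-\lambda}{s_+},\quad \delta=x+\e(1-s_+).
\]
The outermost radial orbit is $x=\lambda=0$. Near it $\sin\om\tau\neq0$, because $T_0\in\mathcal T$. By Proposition~\ref{propF}, $s$ and $ds/dy$ belong to $\R(y)$ and contain no logarithms. Hence $\delta/x$ has no logarithms either. Up to terms of higher order, $\delta=x$ and $\e=x-\lambda$.

\begin{theorem}\label{expand}
Let $\psi$ be the potential of a mode.
\begin{enumerate}
\item[\rm(a)] We have $\psi=y^{q-1/2}\Psi$ with $\Psi\in\R(y)$, $\psi-\psi(0)\in s\R(s)$, and $G_\pm\in\R(x,\lambda)$. The terms of order zero of $G_\pm$ do not contain $\lambda$. If $\psi$ is analytic at the centre, $G_\pm$ contain $\lambda$ only through integer powers.
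\item[\rm(b)] $\Psi$ is a sum of contributions of the terms of $G_+$ and of $\Psi$. Terms without logarithms contribute no logarithms. A term of $\Psi$ contributes terms of higher order, and a term of $G_+$ contributes terms of the same or higher order. Up to higher order, the term $\e^i\delta^{n-i}\log^j\delta$ of $G_+$ contributes
\[
\frac{k\,\mathsf b_n}{k+i}\,y^n\log^jy,\qquad \mathsf b_n=\frac{(q+\frac12)g_1}{g^{q+1/2}}\,\frac{\Gamma(n+k+1)\,\Gamma(q+\frac12)}{\Gamma(k+1)\,\Gamma(n+q+\frac12)}.
\]
\item[\rm(c)] Suppose that $\psi$ is analytic at the centre, and that the logarithmic terms of $G_-$ have order at least $d$. Let $B_{ij}$ be the coefficient of $\e^i\delta^{n-i}\log^j\delta$ in $G_-$, where $n=d+qj$. Then
\begin{equation}\label{cancel}
\sum_i(-1)^i\,\Gamma(k+i)\,\Gamma(n-i+1)\,B_{ij}=0\qquad\text{for every }j\geq1 .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
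Assume that the two expansions of $\psi$ in (a) hold with remainders $O(y^M)$ and $O(s^M)$. By Proposition~\ref{trace}(a) this is true for $M=\frac14$. Split the integrals in \eqref{Gpm} at a small fixed $s_1$, and apply Propositions~\ref{edge} and~\ref{inner}. The outer parts are holomorphic in $\lambda$ in a fixed disc, and their expansions in $x$ are uniform there. Thus $G_\pm\in\R_M(x,\lambda)$. Only the inner parts can produce $\log\lambda$ or fractional powers of $\lambda$, and this gives the last two statements of (a). We now use \eqref{poisson} to replace $M$ by $M+1$.

\emph{The edge.} The domain of integration in \eqref{poisson} is $0<\lambda<x<y$, and
\[
\tfrac12p^2=(y-x)(1-\e\,s[x,y]).
\]
Use the second formula in \eqref{Gt}, and substitute $x=\sigma_1y$, $\lambda=\sigma_2x$. The difference $\tau-t$ becomes $\sqrt y$ times a series in $\R(y)$ without logarithms. Expanding in $y$ gives coefficients that are integrable in $\sigma_1,\sigma_2$. Hence $\Delta\psi\in y^{k+1/2}\R_M(y)$. Since $\psi=\psi'=0$ at the edge, two integrations give $\psi\in y^{q-1/2}\R_M(y)$.

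These operations create no logarithms. The terms that contain $\psi$ on the right-hand sides of \eqref{Gt} and \eqref{poisson} carry the additional factor $y^{q-1/2}$. For a term of $G_+$, the leading coefficient comes from
\[
\int_0^y\!\!\int_0^x\frac{\e^{k+i-1}x^{n-i}}{\sqrt{y-x}}\,d\e\,dx=\frac{\sqrt\pi\,\Gamma(n+k+1)}{(k+i)\,\Gamma(n+k+\frac32)}\,y^{n+k+1/2}.
\]
The two integrations divide it by $(n+k+\frac32)(n+k+\frac52)$. The constant is fixed by the case $G_+=1$. In that case the leading terms of \eqref{poisson} are $4g^2\psi_{yy}=4\pi(q-\frac32)\varrho_0y^{q-5/2}$. So $\mathsf b_0=\pi\varrho_0/(g^2(q-\frac12))$, which is the stated value. This proves (b), once (a) is known.

\emph{The centre.} Let $\phi$ be a smooth function of the apocentre that equals one near the edge and has small support. For the orbits in its support, and for small $s$,
\[
\tfrac12p^2=(1-s/s_+)(\lambda_+-\lambda),\qquad \lambda_+=\frac{F(s)-xs/s_+}{1-s/s_+}.
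\]
Here $\lambda_+/s$ is positive and analytic in $s$, and $\lambda_+>x$ exactly when $x<F(s)$. Continue $\Phi'$ analytically to small negative $\e$. Then
\[
\int\Phi'G\,d\bv=R_1+R_2-R_3 .
\]
The term $R_1$ is the integral of $(1-\phi)\Phi'G$. The terms $R_2$ and $R_3$ are the integrals of $\phi\Phi'G$ over $\{x>0,\ 0<\lambda<\lambda_+\}$ and over $\{0<x<F(s),\ x<\lambda<\lambda_+\}$.

In $R_2$ and $R_3$ use the first formula in \eqref{Gt}, and substitute $\lambda=\sigma\lambda_+$. Then $t$ is $\sqrt s$ times an analytic function of $s$. In $R_3$ also substitute $x=\sigma'F(s)$. We find $R_2\in\R_M(s)$ and $R_3\in s^k\R_M(s)$. If $\psi$ is not analytic at the centre, Proposition~\ref{psido} gives $R_1\in\R_M(s)$. Then $\Delta\psi\in\R_M(s)$ and $\psi-\psi(0)\in s\R_M(s)$. This completes the induction and proves (a).

Suppose finally that $\psi$ is analytic at the centre. Then $R_1$ is smooth in $\bx$, because $G$ is analytic on the support of $1-\phi$. The expansion of $R_2$ contains only integer powers of $s$. By \eqref{poisson}, $R_3$ has no logarithms. Its logarithms can only come from those of $G_-$. We have
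\[
\int_0^\lambda(x-\lambda)^{k+i-1}x^{n-i}\,dx=(-1)^{k+i-1}\frac{\Gamma(k+i)\,\Gamma(n-i+1)}{\Gamma(n+k+1)}\,\lambda^{n+k}.
\]
The remaining integration in $\lambda$ gives a nonzero factor that does not depend on $i$. Hence the coefficient of $s^{n+k}\log^js$ in $R_3$ is a nonzero multiple of the sum in \eqref{cancel}. This proves (c).
\end{proof}

\subsection{The leading logarithms}

Write $\Psi=\Psi_0+\Psi_1$, where $\Psi_1$ collects the terms with logarithms. Let $G_{\rm loc}(\delta,\e)$ be the series without logarithms that Proposition~\ref{edge}(d) associates with $\Psi_0$, and put
\[
N:=G_+-G_{\rm loc}.
\]
With $\mathsf c_n$ as in Proposition~\ref{edge}(c), define $\kappa(n):=\mathsf b_n\mathsf c_n(0)$. Then
\begin{equation}\label{kappa}
\kappa(n)=\frac{(k+1)(k+2)(k+3)}{(n+k+1)(n+k+2)(n+k+3)}\quad(n\in\mathbb N_0),\qquad \kappa(n)=0\quad(n\notin\mathbb N_0).
\end{equation}
By Theorem~\ref{expand}(b), $\Psi(0)=\mathsf b_0G_+(0,0)$. Since $\kappa(0)=1$, it follows that
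\begin{equation}\label{affine}
G_{\rm loc}(0,\e)=c_*(g+\e),\qquad c_*:=G_+(0,0)/g,\qquad N(0,0)=0 .
\end{equation}
By Proposition~\ref{edge}(a), the part of order zero of $\om\tau$ is
\[
\varphi:=\tfrac12\om T_0+\zeta,
\]
where $\zeta$ is a nonzero multiple of $\delta^q\log\delta$.

\begin{proposition}\label{leading}
Suppose that $N$ and $\Psi_1$ have no terms of order less than $d$, and that either $d=0$ or $\psi$ is analytic at the centre. Then the logarithmic terms of $G_-$ have order at least $d$. Write the terms of order $d$ of $N$, and the logarithmic terms of order $d$ of $G_-$, as
\[
\sum_{0\leq i\leq d}\e^i\delta^{d-i}A_i(\zeta),\qquad \sum_{0\leq i\leq d}\e^i\delta^{d-i}B_i(\zeta),
\]
with formal power series $A_i$ and $B_i$. Let $A_{ij}$ be the coefficient of $\zeta^j$ in $A_i$, and let
\begin{equation}\label{feedback}
\Pi(\zeta):=\sum_{j\geq1}\kappa(d+qj)\sum_i\frac{k\,A_{ij}}{k+i}\,\zeta^j .
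\end{equation}
Then
\begin{equation}\label{ode}
A_0'=(\Pi-A_0)\cot\varphi,\qquad B_0'=\frac{\Pi-A_0}{\sin\varphi}.
\end{equation}
For $i\geq1$ there are constants $\gamma_i$ such that $A_i=\gamma_i/\sin\varphi$ and $B_i=\gamma_i\cot\varphi+{\rm const}$. If all $A_i$ vanish, $\Psi_1$ has no terms of order $d$.
\end{proposition}

\begin{proof}
The terms of order $d$ have the stated form by Theorem~\ref{expand}(a). The logarithmic terms of $G_+$ are those of $N$. So Theorem~\ref{expand}(b) gives the terms of order $d$ of $\Psi_1$ as linear combinations of the $A_{ij}$, and the last statement follows.

Let $\partial$ be the formal derivative with respect to $\log\delta$, or equivalently $\log x$. It annihilates exactly the terms that do not contain this logarithm, and it raises the order of the others by $q$. We have $\partial\tau=\tau_1$, with $\tau_1$ as in Proposition~\ref{edge}. By parts (c) and (d) of that proposition,
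\[
\partial\int_0^\tau\psi\,e^{\pm i\om t}dt=\tau_1e^{\pm i\om\tau}\bigl(G_{\rm loc}+\delta^d\Pi(\zeta)+\text{terms of order}>d\bigr).
\]
Apply $\partial$ to \eqref{Gpm}. The terms with $G_{\rm loc}$ cancel exactly. Up to terms of order greater than $d+q$,
\[
\partial(N\sin\om\tau)=\om\tau_1\delta^d\,\Pi\cos\om\tau,\qquad \partial G_-=\partial(N\cos\om\tau)+\om\tau_1\delta^d\,\Pi\sin\om\tau .
\]
So the logarithmic terms of $G_-$ have order at least $d$. The leading term of $\om\tau_1$ is $\partial\zeta$. Therefore
\[
(A_0\sin\varphi)'=\Pi\cos\varphi,\qquad B_0'=(A_0\cos\varphi)'+\Pi\sin\varphi,
\]
and for $i\geq1$ the same equations hold without $\Pi$. They are equivalent to the assertions.
\end{proof}

\section{Absence of embedded eigenvalues}\label{abs}

The orbits with apocentre exactly at the edge have $\delta=0$, and they are parametrized by $\e\in(-g,0]$. On them we define
\begin{equation}\label{W0}
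W_0(\e):=\om\int_0^\tau\psi\cos\om t\,dt-c_*(g+\e)\sin\om\tau .
\end{equation}
By Theorem~\ref{analytic}, $W_0$ is analytic on $(-g,0)$. It is also analytic at $\e=0$ if $\psi$ is analytic at the centre. We first remove the condition $T_l<T_0$ from Corollary~\ref{centre1}.

\begin{proposition}\label{centre2}
The potential of every mode is analytic at the centre.
\end{proposition}

\begin{proof}
By Corollary~\ref{centre1} we can assume that some $T_l>T_0$. The curve $\{T=T_l\}$ then ends at an orbit with $\delta=0$ and $\e=\e_1\in(-g,0)$.

Apply Proposition~\ref{leading} with $d=0$. By \eqref{affine}, $A_0(0)=0$. If $A_0=O(\zeta^j)$, then $\Pi=O(\zeta^j)$ by \eqref{feedback}, and $A_0=O(\zeta^{j+1})$ by \eqref{ode}. Hence $A_0=0$, and $\Psi_1$ has no terms of order zero.

Now consider, for $\e$ near $\e_1$, the expansion in $\delta$ of
\[
W:=\om\int_0^\tau\psi\cos\om t\,dt-G_{\rm loc}\sin\om\tau .
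\]
The part of the integral near the pericentre is analytic in $(\delta,\e)$, by Theorem~\ref{analytic}. By Proposition~\ref{edge}, $W\in\R(\delta)$ with coefficients analytic in $\e$, and all terms of $\partial W$ have order greater than $q$ in $\delta$. So the only term of order zero of $W$ is $W_0(\e)$.

Put $Z=\delta^q\log\delta$. The resonant curve is $\tau_0+(\tau_1/\delta^q)Z=T_l/2$, and $\partial_\e\tau_0\neq0$ by \eqref{mono}. Hence on this curve $\e=\mathcal E(\delta,Z)$, with $\mathcal E$ analytic and $\partial_Z\mathcal E(0,0)\neq0$. By Corollary~\ref{centre1}, $W$ vanishes on the curve. The terms of order zero give $W_0(\mathcal E(0,Z))=0$ as a power series in $Z$. Thus $W_0$ vanishes identically.

After an integration by parts, this says that $\int_a^1u\sin\om t\,dz=-c_*(g+\e)\sin\om\tau$ on the orbits with $b=1$. The right-hand side is analytic at $a=-1$, and so is the part of the integral over $(z_1,1)$. We conclude by Proposition~\ref{abel}(a), as in Corollary~\ref{centre1}.
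\end{proof}

\begin{theorem}\label{rigid}
Every mode is zero.
\end{theorem}

\begin{proof}
\emph{Step 1: $N=0$ and $\Psi_1=0$.} Otherwise let $d$ be the lowest order that occurs in $N$ or in $\Psi_1$. By Proposition~\ref{centre2}, both Proposition~\ref{leading} and \eqref{cancel} apply. Let $B_{0j}$ and $[\cot\varphi]_j$ be the coefficients of $\zeta^j$ in $B_0$ and in $\cot\varphi$. Then \eqref{cancel} reads
\[
B_{0j}=-\rho(d+qj)\,[\cot\varphi]_j\quad(j\geq1),\qquad
\rho(n):=\sum_{1\leq i\leq d}\frac{(-1)^i\,\Gamma(k+i)\,\gamma_i}{\Gamma(k)\,n(n-1)\cdots(n-i+1)} .
\]
We claim that the rational function $\rho$ is zero. Write $\rho(n)=\sum_{0\leq m\leq d-1}\rho_m/(n-m)$, and put $\nu_m=(d-m)/q>0$. Summing the series, we get
\[
B_0(\zeta)=-\sum_m\frac{\rho_m}q\,\zeta^{-\nu_m}\int_0^\zeta\zeta_1^{\nu_m-1}\bigl(\cot\varphi(\zeta_1)-\cot\varphi(0)\bigr)\,d\zeta_1 .
\]
By \eqref{ode},
\begin{equation}\label{fromB}
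A_0'=B_0'\cos\varphi,\qquad \Pi=A_0+B_0'\sin\varphi .
\end{equation}
So $B_0$, $A_0$ and $\Pi$ converge near $\zeta=0$. They continue analytically along every path that avoids $0$ and the poles of $\cot\varphi$.

If $d$ is not an integer, \eqref{kappa} and \eqref{feedback} say that $\Pi=0$. If $d$ is an integer, they say that
\begin{equation}\label{euler}
\prod_{m=1}^3\Bigl(q\zeta\frac d{d\zeta}+d+k+m\Bigr)\Pi=(k+1)(k+2)(k+3)\,A_0+\frac{\rm const}{\sin\varphi}+{\rm const}.
\end{equation}
Start in the upper half plane and go once around a pole of $\cot\varphi$. Denote the increments of the three functions by $B^\sharp$, $A^\sharp$ and $\Pi^\sharp$. They satisfy \eqref{fromB}, and either $\Pi^\sharp=0$ or \eqref{euler} without its last two terms. By the residue theorem, $B^\sharp=\sum C_m\zeta^{-\nu_m}$, where $C_m\neq0$ exactly when $\rho_m\neq0$.

Suppose that $\rho\neq0$. Then $(B^\sharp)'$ is a nonzero combination of powers of $\zeta$. As $\zeta\to+i\infty$, \eqref{fromB} gives
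\[
A^\sharp\sim\tfrac i2(B^\sharp)'e^{-i\varphi},\qquad \frac{d^m\Pi^\sharp}{d\zeta^m}\sim(-i)^m\,i\,(B^\sharp)'e^{-i\varphi}\quad(0\leq m\leq3).
\]
So $\Pi^\sharp\neq0$. Moreover, in the equation \eqref{euler} for the increments, the left-hand side exceeds the right-hand side by a factor of size $|\zeta|^3$. This contradiction proves that $\rho=0$.

The functions $1/(n(n-1)\cdots(n-i+1))$ are linearly independent, so all $\gamma_i$ vanish. Also $B_0=0$. By \eqref{fromB}, $A_0=\Pi$ is constant, and it is zero because $\Pi(0)=0$. Hence neither $N$ nor $\Psi_1$ has terms of order $d$, against the choice of $d$.

\emph{Step 2: $c_*=0$.} By \eqref{Gpm} and \eqref{affine}, the Taylor series of $W_0$ at $\e=0$ is $N(0,\e)\sin\om\tau=0$. Since $W_0$ is analytic on $(-g,0]$, it vanishes identically. Now let the pericentre $a$ tend to $1$ in \eqref{W0}. The integral is $O((1-a)^{q-1/2})$. On the other hand, $g+\e\geq c(1-a)$ because $F''<0$, and $|\sin\om\tau|\geq c(1-a)$ by \eqref{mono}. As $q-\frac12>2$, we get $c_*=0$. Therefore $\Psi(0)=0$, and
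\begin{equation}\label{final}
\int_0^\tau\psi\cos\om t\,dt=0\qquad\text{on all orbits with }b=1 .
\end{equation}

\emph{Step 3: $\psi=0$.} Suppose that the series $\Psi=\Psi_0$ has a lowest nonzero term $\beta y^n$. Then $n>0$. By Step 1 and Proposition~\ref{edge}(c), $G_+=G_{\rm loc}=\beta\mathsf c_n(0)\delta^n$ up to higher order. By Theorem~\ref{expand}(b), $\beta=\kappa(n)\beta$. This is impossible, since $\kappa(n)<1$. So $\psi$ vanishes to infinite order at the edge. By \eqref{final} and Proposition~\ref{abel}(b), $\psi=0$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $f_0$ be a King model, a polytrope with $k\in\{1,2,3\}$, or any other steady state as in Subsection~\ref{steady}.
\begin{enumerate}
\item[\rm(a)] $1-K(\om)$ is invertible for every $\om>0$ with $\om^2\in\sigma_{\rm ess}(\A)\setminus\Theta$.
\item[\rm(b)] The spectrum of $\A$ in $\sigma_{\rm ess}(\A)\setminus\Theta$ is purely absolutely continuous. In particular, $\A$ has no embedded eigenvalues outside $\Theta$.
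\item[\rm(c)] The orthogonal complement of $\mathcal H_{\rm ac}(\A)$ is spanned by eigenvectors whose eigenvalues are in the discrete spectrum or in $\Theta$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) follows from Theorem~\ref{rigid} and the Fredholm alternative. For $\im\om>0$ the resolvent equation gives
\[
\J(\A-\om^2)^{-1}\J^*=(1-K(\om))^{-1}K(\om).
\]
By (a) and Proposition~\ref{lap}, this operator is continuous up to the open set $\sigma_{\rm ess}(\A)\setminus\Theta$. By Stone's formula, the spectral measures of the vectors in the range of $\J^*$ are absolutely continuous there. The same then holds on the smallest reducing subspace of $\A$ that contains this range. On its orthogonal complement $\J=0$, so $\A$ coincides with $\A_0$, which is absolutely continuous. This proves (b). The rest of the spectrum is countable, and (c) follows.
\end{proof}

\section{Landau damping and large time dynamics}\label{land}

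\begin{theorem}\label{damping}
Let $f_0$ be as in Theorem~\ref{main}. Let $(h,\mathbf F)$ solve \eqref{wave}, with $h(0)\in D[\sqrt\A]$, $\partial_th(0)\in\mathcal H$ and $\mathbf F(0)\in\mathcal L$. Then, in the norm of $\mathcal L$,
\[
\mathbf F(t)=\mathbf F_\infty+\sum_n\bigl(\mathbf F_n^+e^{i\om_nt}+\mathbf F_n^-e^{-i\om_nt}\bigr)+o(1),\qquad t\to\pm\infty,
\]
where each $\om_n^2$ is an eigenvalue of $\A$ that lies outside $\sigma_{\rm ess}(\A)$ or in $\Theta$. The time derivative of the remainder also tends to zero. The sum is absent if the data are orthogonal to the corresponding eigenvectors. If the initial perturbation is odd in $\bv$, then $\mathbf F_\infty=0$.
\end{theorem}

\begin{proof}
We use the compactness argument of \cite{We}. Integrating \eqref{wave}, we find
\[
\mathbf F(t)=\mathbf F_\infty+\sqrt{4\pi}\,\J\A^{-1/2}\Bigl(\sin(t\sqrt\A)\,h(0)-\cos(t\sqrt\A)\,\A^{-1/2}\partial_th(0)\Bigr),
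\]
with $\mathbf F_\infty=\mathbf F(0)+\sqrt{4\pi}\,\J\A^{-1}\partial_th(0)$. For an odd initial perturbation, $\mathbf F(0)=0$ and $\partial_th(0)=0$.

Decompose the data according to Theorem~\ref{main}(c). The eigenvectors give the sum. By the Riemann-Lebesgue lemma, the absolutely continuous part of the expression in parentheses tends weakly to zero, and so does its time derivative. Finally, $\J\A^{-1/2}$ is compact, because $K(i)$ is compact and $D[\sqrt\A]=D[\sqrt{\A_0}]$.
\end{proof}

\section{Conclusions}\label{concl}

For King models of any concentration and for the polytropes with $k=1,2,3$, every spherically symmetric oscillation that resonates with the stars is damped, provided that its frequency is not a threshold. The question of linear Landau damping for these galaxies is thereby reduced to the spectral gaps, where the criteria of \cite{HRS} and \cite{Ku} are available for the lowest gap, and to the discrete set $\Theta$.

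We have not decided whether a threshold can be an eigenvalue. We have not treated non-integer exponents $k$, for which the singularities at the edge have a different structure, or perturbations without spherical symmetry. The proof does not apply in plane symmetry, where a given frequency resonates with only finitely many orbits.

\appendix
\section{Appendix}

We begin with two facts on Abel equations.

\begin{proposition}\label{abel}
\begin{enumerate}
\item[\rm(a)] Let $m$ be analytic near $[-1,z_1]^2$, with $m(z,z)\neq0$, and let $u$ be continuous on $(-1,z_1]$. If $f(a)=\int_a^{z_1}u(z)\sqrt{z-a}\,m(a,z)\,dz$ extends analytically to $a=-1$, then so does $u$.
\item[\rm(b)] Let $\psi$ be continuous on $(-1,1]$ and vanish to infinite order at $z=1$. If \eqref{final} holds, then $\psi=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Multiply by $(a-a')^{-1/2}$ and integrate over $a'<a<z_1$. This gives
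\[
\int_{a'}^{z_1}u(z)(z-a')\,m_1(a',z)\,dz=\int_{a'}^{z_1}\frac{f(a)\,da}{\sqrt{a-a'}},
\]
where $m_1$ is analytic and $m_1(z,z)\neq0$. The right-hand side is analytic at $a'=-1$. Two derivatives give a Volterra equation of the second kind with analytic kernel. Move the integral over $(z_2,z_1)$ to the right-hand side, with $z_2$ close to $-1$. The remaining equation is solved by iteration in a disc that contains $-1$ and $z_2$.

(b) Put $v=\psi/\sqrt{1-z}$ and $m(a,z)=Q(a,z,1)\cos\om t(z)$. Then $\int_a^1v\,m\,(z-a)^{-1/2}dz=0$. By \eqref{time},
\[
|t|\leq C\sqrt{\frac{z-a}{1-a}},\qquad |\partial_at|\leq\frac C{\sqrt{(z-a)(1-a)}},
\]
so $|\partial_am|\leq C/(1-a)$. The same integration as in (a) gives $\int_{a'}^1v(z)m_1(a',z)\,dz=0$, with
\[
m_1(a',z)=\int_0^1\frac{m(z-\sigma(z-a'),z)}{\sqrt{\sigma(1-\sigma)}}\,d\sigma,\qquad m_1(z,z)\geq c,\qquad |\partial_{a'}m_1|\leq\frac C{1-a'} .
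\]
Differentiating, $|v(a)|\leq C(1-a)^{-1}\int_a^1|v|$. Hence $(1-a)^{-C}\int_a^1|v|$ is nondecreasing in $a$. It tends to zero as $a\to1$, so it vanishes.
\end{proof}

The next results rest on two elementary remarks. First, let $H(\sigma)=\sum H_m\sigma^m$ be holomorphic in the unit disc and integrable on $(0,1)$, and let $\beta>0$. Subtracting a Taylor polynomial from $H$, one finds
\begin{equation}\label{basic}
\int_\delta^{\eta_0}\eta^{\beta-1}\log^j\eta\;H(\delta/\eta)\,d\eta=\text{analytic}-\frac{H_\beta}{j+1}\,\delta^\beta\log^{j+1}\delta+\delta^\beta\mathcal P(\log\delta).
\end{equation}
Here $\mathcal P$ is a polynomial of degree at most $j$. If $\beta$ is not an integer, $H_\beta:=0$ and the coefficient of $\log^j\delta$ in $\mathcal P$ does not depend on $j$. The coefficients of $H=(1-\sigma)^{-1/2}$ will be denoted by
\[
\mathsf h_m=\frac{\Gamma(m+\frac12)}{\sqrt\pi\,\Gamma(m+1)}\quad(m\in\mathbb N_0),\qquad \mathsf h_m=0\quad(m\notin\mathbb N_0).
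\]

Second, suppose that an integrand is holomorphic in $\delta$ for $|\delta|<c\eta$ and is $O(\eta^{M-1})$ there. Suppose also that its integral from the turning point up to $\eta=2|\delta|/c$ is $O(|\delta|^M)$. Then by Taylor's formula and Cauchy's estimates, its integral up to $\eta_0$ is a polynomial in $\delta$ plus $O(|\delta|^M)$. We call this the \emph{remainder estimate}.

In the following proposition the apocentre is real and close to $1$, and $\e$ is complex and close to a given $\e_0\in(-g,0]$. Then $\delta=F(s_+)+\e(1-s_+)$ lies in a narrow sector. We fix $s_1$ between the turning points and put
\[
I_\pm:=\int_{s>s_1}\psi\,e^{\pm i\om t}\,dt .
\]
Orders refer to $\delta$ alone, and $\partial$ is the formal derivative with respect to $\log\delta$.

\begin{proposition}\label{edge}
\begin{enumerate}
\item[\rm(a)] $\tau=\tau_0+\tau_1\log\delta$, where $\tau_0$ and $\tau_1/\delta^q$ are analytic in $(\delta,\e)$ and $\tau_1/\delta^q\neq0$.
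\item[\rm(b)] Let $\psi$ be bounded, and $\psi=y^{q-1/2}\Psi+O(y^M)$ with $\Psi$ a combination of admissible monomials. Then $I_\pm\in\R_M(\delta)$, uniformly in $\e$ and with coefficients analytic in $\e$.
\item[\rm(c)] The monomial $y^n\log^jy$ of $\Psi$ contributes to $\partial I_\pm$ the series
\[
\tau_1e^{\pm i\om\tau}\bigl(\mathsf c_n(\e)\,\delta^n\log^j\delta+\text{higher order}\bigr),\qquad
\mathsf c_n(\e)=\frac{\mathsf h_{q+n}}{\mathsf h_q}\,\frac{g^{q+n-1/2}(g+\e)^{1-n}}{(q+\frac12)g_1}.
\]
\item[\rm(d)] If $\Psi$ has no logarithms, then $\partial I_\pm=\tau_1e^{\pm i\om\tau}G_{\rm loc}$. The series $G_{\rm loc}\in\R(\delta)$ has no logarithms and is the same for both signs.
\end{enumerate}
\end{proposition}

\begin{proof}
Use the variable $\eta=F(s)+\e(1-s)$, for which $\frac12p^2=\eta-\delta$ and $|dt|=J\,d\eta/\sqrt{\eta-\delta}$. By Proposition~\ref{propF}, $J=J_0+\eta^{q-1/2}J_1$, with $J_0$ and $J_1$ analytic in $(\eta,\e)$. The ratio $y/\eta$ is analytic in $(\sqrt\eta,\e)$. At $\eta=0$,
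\begin{equation}\label{J}
J_1/J_0=(q+\tfrac12)\,g_1\,(g+\e)^{-q-1/2},\qquad y/\eta=g/(g+\e).
\end{equation}
The part of the orbit away from the edge contributes analytic functions to $\tau$ and to $I_\pm$.

(a) Put $\xi_\pm=\sqrt\eta\pm\sqrt{\eta-\delta}$, so that $\xi_+\xi_-=\delta$. The integrals $L_m=\int_\delta^\eta\eta_1^{m-1/2}(\eta_1-\delta)^{-1/2}d\eta_1$ satisfy
\[
L_0=\log(\xi_+^2/\delta),\qquad mL_m=\eta^{m-1/2}\sqrt{\eta-\delta}+(m-\tfrac12)\,\delta L_{m-1}.
\]
Summing over the Taylor series of $J_0$ and $J_1$, we get
\[
\tau-t=\sqrt{\eta-\delta}\;V-\tau_1\log(\xi_+^2/\delta),\qquad \tau_1=-\mathsf h_qJ_1(0,\e)\,\delta^q+O(\delta^{q+1}),
\]
with $V$ analytic in $(\sqrt\eta,\delta,\e)$ and $\tau_1$ analytic. At a fixed $\eta=\eta_0>0$ the time $t$ is analytic in $(\delta,\e)$. This proves (a), and also
\begin{equation}\label{texp}
t=\tau_0-\sqrt{\eta-\delta}\;V+2\tau_1\log\xi_+,\qquad 2\log\xi_+=\log\eta+2\log\bigl(1+\sqrt{1-\delta/\eta}\bigr).
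\end{equation}

(b), (c) The term $O(y^M)$ is covered by the remainder estimate, with $y$ as the variable of integration. For $\Psi=y^n\log^jy$, insert \eqref{texp} and expand. Up to an error covered by the remainder estimate, the integrand is a finite sum of terms
\[
\delta^m\eta^{\beta-1}\log^{j'}\eta\;H(\delta/\eta),\qquad m+\beta-qj'\geq q+n-qj .
\]
By \eqref{basic}, their integrals contain only admissible monomials. This proves (b). The terms for which equality holds are those of
\[
J_0\,(y/\eta)^{q+n-1/2}\,\eta^{q+n-1}\log^j\eta\;(1-\delta/\eta)^{-1/2}\,e^{\pm i\om(\tau_0+\tau_1\log\eta)},
\]
with $J_0$, $y/\eta$, $\tau_0$ and $\tau_1/\delta^q$ evaluated at $\eta=\delta=0$. By \eqref{basic}, up to higher order,
\[
\partial I_\pm=-\mathsf h_{q+n}\,J_0\,(y/\eta)^{q+n-1/2}\,\delta^{q+n}\log^j\delta\;e^{\pm i\om\tau}.
\]
Dividing by $\tau_1$ and using \eqref{J}, we obtain (c).

(d) It is enough to take $\Psi=y^n$. The function $2\sqrt\eta\,J\psi\,e^{-i\om\sqrt{\eta-\delta}\,V}$ is a convergent series $\sum Z_{mm'}\xi_+^m\xi_-^{m'}$, in which $m+m'\geq2q$. Changing the sign of $\om$ exchanges $\xi_+$ and $\xi_-$. Moreover, $d\eta/\sqrt{\eta-\delta}=2\sqrt\eta\,d\xi_+/\xi_+$. Integrating term by term from $\xi_+=\sqrt\delta$, we find
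\[
I_\pm=\text{analytic}\pm\frac{e^{\pm i\om\tau}}{i\om}\,G_{\rm loc},\qquad
G_{\rm loc}=-i\om\sum_{m,m'}\frac{Z_{mm'}\,\delta^{(m+m')/2}}{m-m'+2i\om\tau_1}.
\]
The terms with $m=m'$ are analytic, at both limits of integration, because $m\geq q$. Applying $\partial$ gives (d).
\end{proof}

The last two propositions concern the centre. In both, $\psi$ is a constant, plus $s$ times a combination of admissible monomials in $s$, plus $O(s^M)$.

\begin{proposition}\label{inner}
For small $s_1$, and for $(\e,\lambda)$ near zero, the integrals $\int_{s<s_1}\psi\,e^{\pm i\om t}dt$ belong to $\R_M(\lambda)$, with coefficients analytic in $\e$. Their only term of order zero is the one that does not depend on $\lambda$. They are analytic in $(\e,\lambda)$ if $\psi$ is analytic.
\end{proposition}

\begin{proof}
With $\eta=F(s)-\e s$, the time $t$ is $\sqrt{\eta-\lambda}$ times an analytic function. Hence
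\[
e^{\pm i\om t}dt=\bigl(m_1(\eta-\lambda)^{-1/2}+m_2\bigr)d\eta,
\]
with $m_1$ and $m_2$ analytic in $(\eta,\lambda,\e)$. The last statement follows.

In general, expand and use the remainder estimate. It remains to integrate $\eta^\alpha\log^j\eta$ against $d\eta$ and against $(\eta-\lambda)^{-1/2}d\eta$. Up to analytic terms, both operations raise the degree, and we claim that they do not raise the level. For the first this is clear. For the second use \eqref{basic} with $\beta=\alpha+\frac12$. If $\alpha$ is not an integer, we get an integer power with at most $j+1$ logarithms. If $\alpha$ is an integer, the coefficient of $\lambda^\beta\log^j\lambda$ vanishes, because for $j=0$ the integral is analytic. This proves the claim. So the resulting monomials are admissible. Those that are not constant have positive order, because of the factor $s$ in $\psi$.
\end{proof}

\begin{proposition}\label{psido}
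Suppose that no radial orbit is resonant and that $\psi$ is smooth for $0<r<1$. Then the term $R_1$ in the proof of Theorem~\ref{expand} belongs to $\R_M(s)$.
\end{proposition}

\begin{proof}
In \eqref{Gper} use a partition of unity in $t/T$ and the identity $|\mathbf X(T-t;\bx,\bv)|=|\mathbf X(t;\bx,-\bv)|$. We get
\[
R_1=\int_0^\infty\!\!\int m(t,\bx,\bv)\,\psi(\mathbf X(t))\,d\bv\,dt,
\]
where $m$ is smooth, compactly supported, and zero for $t>2T/3$. For $\bx=0$ and in this range of times, $\mathbf X(t)=0$ only if $t=0$ or $\bv=0$. Away from these points the integrand is smooth. Near them $\mathbf V=(\mathbf X(t)-\bx)/t$ can replace $\bv$ as a variable. Indeed, $\partial\mathbf V/\partial\bv$ is the identity at $t=0$, and it is $\sin(\pi t/T_c)/(\pi t/T_c)$ times the identity at $\bx=\bv=0$. So, up to a smooth function,
\[
R_1=\int_0^\infty\!\!\int\tilde m(t,\bx,\mathbf V)\,\psi(\bx+t\mathbf V)\,d\mathbf V\,dt,
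\]
with $\tilde m$ smooth and compactly supported.

Consider first the remainder $O(|\bx|^{2M})$ of $\psi$. The times $t\leq|\bx|$ contribute $O(|\bx|^{2M+1})$. For $t\geq|\bx|$, the derivatives of order $n$ of the inner integral with respect to $\bx$ are $O(t^{2M-n})$. By Taylor's formula, the remainder contributes a polynomial plus $O(s^M)$.

For the monomials, note that the operator above is pseudodifferential, with symbol
\[
\mathsf a(\bx,\xi)=\int_0^\infty\!\!\int\tilde m\,e^{it\mathbf V\cdot\xi}\,d\mathbf V\,dt .
\]
Taylor expansion of $\tilde m$ in $t$ shows that $\mathsf a$ is a classical symbol of order $-1$. Let $\psi$ be $s^\alpha\log^js$, cut off near zero, and let $L$ be its level. Up to a rapidly decreasing function, $\hat\psi$ is $|\xi|^{-3-2\alpha}$ times a polynomial in $\log|\xi|$ of degree exactly $L-1$, or zero if $L=0$. The Fourier transform of the image of $\psi$, cut off near zero, has the asymptotic expansion
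\[
\sum_{\mathbf n\in\mathbb N_0^3}\frac1{\mathbf n!}\,(i\partial_\xi)^{\mathbf n}\bigl(\partial_{\bx}^{\mathbf n}\mathsf a(0,\xi)\,\hat\psi(\xi)\bigr);
\]
see Section 18.2 of \cite{Hor}. Its terms have lower integer homogeneity and no higher powers of $\log|\xi|$. Since $R_1$ is radial, we can average over rotations. Transforming back, we obtain a smooth function and monomials in $s$ of higher degree and of level at most $L$. These are admissible.
\end{proof}

\end{document}
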